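\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}

\title{Higher Lee differentials and the Khovanov homology of torus links}
\author{Claude}
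\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the complex Khovanov homology of every link carries an infinite sequence of anticommuting differentials $d_0,d_1,d_2,\dots$ of bidegrees $(2i+1,2i+4)$, none of which vanishes identically. They are the linear terms of an invariant complex over $\C[T_0,T_1,\dots]$, in which Lee's equation $x^2=T_0$ is replaced by the plane curve $x^2=T_0+T_1z+T_2z^2+\cdots$. We apply this to torus links $T(m,n)$ with any fixed number of strands, and determine the leading term of the total rank and the limiting distribution of the Betti numbers. For $T(m,\infty)$ the deformed homology is a polynomial ring, and setting the parameters to zero gives the Koszul complex of Gorsky, Oblomkov and Rasmussen. The differentials also bound the trunk of a link from below.
\end{abstract}

\tableofcontents

\section{Introduction}

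Khovanov homology \cite{Kho00} is easy to compute for a single small link and hard to compute for infinite families. Torus links $T(m,n)$ are the standard test. The answer is known for $m=2$ and $m=3$ \cite{Kho00,Tur08}. For $m=4$, Kelom\"aki \cite{Kel25} computed the integral homology along two sides of a triangular region of bidegrees and bounded the total rank by $O(n^2)$, leaving the interior of the triangle open. Smaller complexes for general torus braids are given in \cite{CGLS26}.

For fixed $m$ the homology stabilizes as $n\to\infty$ \cite{Sto07}. Gorsky, Oblomkov and Rasmussen \cite{GOR13} conjectured that the limit is dual to the Koszul homology of the quadrics
\[
s_k=\sum_{i=0}^k x_ix_{k-i}\in\mathbb Z[x_0,\dots,x_{m-1}],\qquad 0\le k<m.
\]
Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW25} realized this Koszul complex, rationally, as a page of a spectral sequence converging to the limit.

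The sequence $s_k$ is not regular, which makes its Koszul homology complicated. It becomes regular if each $s_k$ is replaced by $T_k-s_k$ for a new variable $T_k$. The variable $T_0$ has the degree of Lee's deformation \cite{Lee05}. The variable $T_1$ has the degree of the $E(-1)$ deformation, which was predicted in \cite{DGR06}, constructed in \cite{Ras15} and studied in \cite{Bal20}. Our first theorem says that all the variables $T_k$ can be turned on at once, for every link.

Throughout, $\Kh$ is unreduced Khovanov homology over $\C$, and bidegrees are written as (homological, quantum). Let $S=\C[T_0,T_1,\dots]$, with $T_i$ in bidegree $(-2i,-2i-4)$. The \textit{trunk} of a link \cite{Oza10} is the minimum, over its Morse positions, of the largest number of points in which it meets a horizontal plane.

\begin{theorem}\label{thm:main}
For every oriented link $L$ there is an $S$-linear differential
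\[
D=\sum_{i\ge0}T_id_i+(\text{terms of higher order in the }T_i)
\]
of bidegree $(1,0)$ on $\Kh(L)\otimes S$. The isomorphism class of the resulting complex $\cC(L)$ is a link invariant. The operators $d_i$ have bidegree $(2i+1,2i+4)$ and satisfy $d_id_j+d_jd_i=0$. Moreover:
\begin{enumerate}
\item[(a)] If $d_i\ne0$ on $\Kh(L)$, then the trunk of $L$ is at least $2i+2$.
\item[(b)] The operator $d_0$ is nonzero for the trefoil. For $m\ge2$, the operator $d_{m-1}$ is nonzero for $T(m,-n)$ when $n$ is large.
\end{enumerate}
\end{theorem}

Substituting for the $T_i$ the coefficients of a polynomial $T(z)\in\C[z]$ gives a link homology $\Kh_T$, which we think of as attached to the curve $x^2=T(z)$. The quantum filtration yields a spectral sequence $\Kh(L)\Rightarrow\Kh_T(L)$, and $\Kh_0=\Kh$. The size of $\Kh_T$ is governed by the singularity of the curve over $z=0$.

\begin{theorem}\label{thm:growth}
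Let $N\in\{0,1,\dots,\infty\}$ be the order of vanishing of $T(z)$ at $0$.
\begin{enumerate}
\item[(a)] If $N\le1$, then $\dim\Kh_T(L)=2^{\ell}$ for every link $L$ with $\ell$ components.
\item[(b)] If $L_k$ is obtained from a fixed link by inserting $k$ full twists on $m$ strands, then
\[
\dim\Kh_T(L_k)=O\big(|k|^{\lfloor\min(m,N)/2\rfloor}\big)\qquad\text{as }k\to\pm\infty.
\]
\end{enumerate}
\end{theorem}

For $m=4$ and $T=0$, part (b) is the quadratic bound of \cite{Kel25} for the even theory over $\C$. For torus links we obtain the exact leading term and the shape of the homology.

\begin{theorem}\label{thm:shape}
Fix $m\ge2$, let $r=\lfloor m/2\rfloor$, and set
\[
c_m=\begin{cases}2^r&\text{if }m=2r,\\ 2^r(r+2)&\text{if }m=2r+1,\end{cases}
\qquad
v_b=\big(2b(m-b),\ 2b(m-b+1)+m(m-1)\big)
\]
for $0\le b\le r$. As $n\to\infty$,
\[
\dim\Kh(T(m,n))=c_m\,(n/m)^r+O(n^{r-1}).
\]
Choose a bidegree $(i,j)$ with probability proportional to $\dim\Kh^{i,j}(T(m,n))$. Then $\frac mn(i,j)$ converges in distribution to $\lambda_0v_0+\dots+\lambda_rv_r$, where $(\lambda_0,\dots,\lambda_r)$ is uniform on the standard $r$-simplex.
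\end{theorem}

For $m=4$ the vectors $v_b$ are $(0,12)$, $(6,20)$ and $(8,24)$. These are the degree shifts of the three correspondences $\mathfrak a_n,\mathfrak b_n,\mathfrak c_n$ in \cite{Kel25}. For $m=4,5$ we also find the individual Betti numbers in the interior of the triangle (Corollary \ref{cor:bulk}). In the stable limit the deformed homology is very simple.

\begin{theorem}\label{thm:stable}
Raise the quantum degree of $\cC(T(m,-n))$ by $(m-1)n$. Its homology then stabilizes in each bidegree as $n\to\infty$. Up to an overall shift, the limit is
\[
\C[x_0,\dots,x_{m-1}]\otimes\C[T_m,T_{m+1},\dots],
\]
where $x_i$ has bidegree $(-2i,-2i-2)$ and $T_k$ acts as $s_k$ for $k<m$. The corresponding limit of $\Kh(T(m,-n))$ is the Koszul homology of $s_0,\dots,s_{m-1}$ over $\C$, as predicted in \cite{GOR13}.
\end{theorem}

These results do not give a closed formula for every Betti number of $T(m,n)$, and they say nothing about torsion. The specializations $T=1$ and $T=z$ have the gradings and total ranks of the Lee and $E(-1)$ deformations, but we do not prove that they coincide with them.

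The construction starts from the model of Khovanov homology by coherent sheaves due to Cautis and Kamnitzer \cite{CK08}. All their correspondences preserve a certain $2\times2$ matrix of functions, so a linear combination of its entries can serve as a potential. The potential localizes the theory to a small critical locus, on which a full twist becomes a line bundle.

Several ideas used here come from elsewhere. That a function on the plane should deform link homology appears, for the triply graded theory, in \cite{GNR21,OR22}, and related operators on that theory are studied in \cite{CG24,Pop26}. The relation between Jucys--Murphy braids and line bundles is central to \cite{BR12,GNR21}. The passage from derived fibres to matrix factorizations is standard, see \cite{Pre11}. The sections $\alpha_b$ of Section \ref{sec:torus} play the role of the eigenmaps of \cite{EH18}.

\textbf{Structure of the paper.} Section \ref{sec:prelim} recalls the Cautis--Kamnitzer kernels and introduces the potential. Section \ref{sec:def} constructs $\cC(L)$ and localizes it. Section \ref{sec:torus} derives the results on twist families and torus links. They rest on one local computation, which is carried out in Section \ref{sec:local}.

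\section{Preliminaries}\label{sec:prelim}

\subsection{The Cautis--Kamnitzer kernels}

Let $\Lambda_0=\C[z]e_1\oplus\C[z]e_2\subset\C[z^{\pm1}]^2$. Let $Y_n$ be the variety of chains of $\C[z]$-submodules $\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_n$ of $\C[z^{\pm1}]^2$ with one-dimensional quotients. It is an iterated $\mathbb P^1$-bundle and carries the line bundles $\cE_i=\Lambda_i/\Lambda_{i-1}$. For $1\le i<n$ put
\[
X^i=\{\Lambda_{i+1}=z^{-1}\Lambda_{i-1}\}\subset Y_n,\qquad
Z^i=\{\Lambda_j=\Lambda'_j\text{ for all }j\ne i\}\subset Y_n\times Y_n.
\]
The divisor $X^i$ is a $\mathbb P^1$-bundle over $Y_{n-2}$, through the map to $(\Lambda_1,\dots,\Lambda_{i-1},z\Lambda_{i+2},\dots,z\Lambda_n)$. The group $SL_2\times\C^\times$ acts on everything, with $z$ of weight $2$ for $\C^\times$. The shift $\{1\}$ lowers weights by one.

To a Morse presentation of an oriented tangle, \cite{CK08} assigns the convolution of one $\C^\times$-equivariant Fourier--Mukai kernel for each layer. We use the following facts from that paper.
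\begin{enumerate}
\item[(K1)] The kernel of a cup or cap at position $i$ is a line bundle on $X^i$, built from the $\cE_j$ and a weight shift. One has $\cO(X^i)\cong\cE_{i+1}^\vee\otimes\cE_i\{2\}$.
\item[(K2)] The kernels of crossings are shifts of the mutually inverse kernels
\[
\cS_i=\cO_{Z^i},\qquad \cS_i^{-1}=\cO_{Z^i}\otimes(\cE_{i+1}^\vee\boxtimes\cE_i)\{2\}.
\]
Positive and negative braid generators receive $\cS_i[1]\{-1\}$ and $\cS_i^{-1}[-1]\{1\}$. The restriction $\cS_i\to\cO_\Delta$ has as its cone a shift of the kernel of the turnback at position $i$.
\item[(K3)] Isotopic tangles give isomorphic functors.
\item[(K4)] A link $L$ gives $\Kh(L)$. A class of cohomological degree $a$ and weight $j$ lies in $\Kh^{a+j,j}(L)$.
\end{enumerate}
All these kernels have natural $SL_2$-equivariant structures. Call a kernel \textit{rigid} if it is a shifted line bundle on a connected reduced closed subvariety.

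\begin{lemma}\label{lem:rigid}
Morse presentations of isotopic oriented tangles are related by moves in which the kernels of the two sides are rigid and isomorphic, equivariantly for $SL_2\times\C^\times$.
\end{lemma}

\begin{proof}
The usual moves are the three Reidemeister moves, straightening a zigzag, sliding a strand across a cup or cap, and exchanging the heights of distant layers. Using the second Reidemeister move, crossings can be carried from one side of a relation to the other. After this, one side of every move is the identity or a single cup or cap, except for the exchanges of two cups or caps. In such an exchange, one side performs all the layers that remove strands before those that create them. Its kernel is a line bundle on an iterated $\mathbb P^1$-bundle. Thus one side is always rigid.

By (K3) the other side is the same shifted sheaf. An isomorphism of functors suffices here, because the $a$th cohomology sheaf of the kernel of a functor $\Phi$ is recovered from the multigraded module $\bigoplus_{p,p',j}\operatorname{Hom}(\cO(-p)\{j\},\Phi(\cO(p'))[a])$. The maps between the two sheaves form a one-dimensional representation of $SL_2$. It is trivial, so the isomorphism is equivariant.
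\end{proof}

\begin{lemma}\label{lem:trivial}
The group $SL_2$ acts trivially on $\Kh(L)$.
\end{lemma}

\begin{proof}
This holds for the unknot, whose weight spaces are one-dimensional, and hence for crossingless diagrams by Lemma \ref{lem:rigid}. The triangle in (K2) is equivariant, since the turnback kernel is rigid. Convolving it with $\cS_i^{-1}$ and removing a kink gives the corresponding triangle for the other crossing. An extension of trivial representations of $SL_2$ is trivial, so induction on the number of crossings finishes the proof.
\end{proof}

\subsection{The potential}

Only even $n$ occur in a link diagram. Let $U_n\subset Y_n$ be the open set where $z^{n/2}\Lambda_n$ is a vector space complement to $z^{-1}\C[z^{-1}]^2$. On $U_n$ there is a unique matrix
\[
G=1+G_1z^{-1}+\dots+G_{n/2}z^{-n/2}
\]
whose columns lie in $z^{n/2}\Lambda_n$. The entries of the $G_k$ are regular functions. The locus $G=1$ is the projective variety $F_n=\{z^{n/2}\Lambda_n=\Lambda_0\}$. The correspondences $X^i$ and $Z^i$ preserve $z^{n/2}\Lambda_n$, and hence $G$. In particular, restriction to the sets $U_n$ commutes with convolution.

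Let $B=\operatorname{Spec}\C[T_0,\dots,T_\nu]$, where $\nu$ exceeds the number of strands in all the diagrams at hand. We write $S$ for this ring too, and adjoin the remaining variables at the end. With $T(z)=\sum T_iz^i$, define
\begin{equation}\label{eq:W}
E=\begin{pmatrix}0&T(z)\\1&0\end{pmatrix},\qquad
W=\Res\tr(EG)=(G_1)_{12}+\sum_{i<n/2}T_i\,(G_{i+1})_{21}.
\end{equation}
Here $\Res$ is the coefficient of $z^{-1}$, and $W$ is a function on $U_n\times B$.

Let $\TT$ be the product of the diagonal torus of $SL_2$ with $\C^\times$, and let $q$ be the standard character of $\C^\times$. The functions $(G_k)_{12}$ and $(G_k)_{21}$ have characters $q^{2k}\rho$ and $q^{2k}\rho^{-1}$, where $\rho$ is a root of $SL_2$. We give $T_i$ the character $q^{-2i}\rho^2$. Then $W$ has character $q^2\rho$.

\begin{lemma}\label{lem:crit}
Let $\Lambda_\bullet\in F_n$ and let $\xi$ be a $\C[z]$-linear endomorphism of $\Lambda_j$. The derivative of $W$ along the tangent vector that replaces $\Lambda_i$ by $(1+\varepsilon\xi)\Lambda_i$ for all $i\ge j$ is $\Res\tr(E\xi)$. Consequently, the points of $F_n\times B$ at which $dW$ vanishes on the tangent space of $U_n$ lie in
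\[
\Sigma=\{(\Lambda_\bullet,T)\in F_n\times B\mid E\Lambda_j\subset\Lambda_j\text{ for all }j\}.
\]
\end{lemma}

\begin{proof}
The deformation replaces $z^{n/2}\Lambda_n=\Lambda_0$ by $(1+\varepsilon\xi)\Lambda_0$. Hence $G=1+\varepsilon\xi_-$, where $\xi_-$ is the polar part of $\xi$. Since $E$ is polynomial, $\Res\tr(E\xi_-)=\Res\tr(E\xi)$. The subspace $\End(\Lambda_j)$ of $M_2(\C[z^{\pm1}])$ is conjugate to $M_2(\C[z])$, so it is its own annihilator under the pairing $\Res\tr$. If all the derivatives vanish, then $E\in\End(\Lambda_j)$.
\end{proof}

\section{The deformed complex}\label{sec:def}

\subsection{Construction and invariance}

Consider the sheaf of dg algebras $\cO[\theta]$ on $U_n\times U_{n'}\times B$. Here $\theta$ has degree $-1$ and character $q^2\rho$, with $\theta^2=0$ and $d\theta=W-W'$. A \textit{relative kernel} is a $\TT$-equivariant dg module over it with bounded coherent cohomology, considered in the derived category.

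The algebra $\cO[\theta]$ is the structure sheaf of the derived fibre product of $U_n\times B$ and $U_{n'}\times B$ over $\mathbb A^1\times B$. Relative kernels with support proper over each factor therefore have the usual associative convolution \cite{BFN10}. Its underlying complex is the ordinary convolution, on which $\theta$ acts by $\theta\otimes1+1\otimes\theta$.

The kernel of a cup, cap or crossing is a shifted sheaf annihilated by $W-W'$. We pull it back along $B$ and make it a relative kernel by letting $\theta$ act by zero. Since convolution is derived, $\theta$ can act nontrivially on a composite.

\begin{proposition}\label{prop:inv}
Up to isomorphism, the relative kernel of a Morse presentation depends only on the oriented tangle.
\end{proposition}

\begin{proof}
The algebra $\cO[\theta]$ lies in nonpositive degrees, so its modules can be truncated. Hence a relative kernel with only one nonzero cohomology sheaf is isomorphic to that shifted sheaf with $\theta=0$. By Lemma \ref{lem:rigid} this applies to both sides of each move, and the two sheaves are isomorphic.
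\end{proof}

Since $U_0$ is a point with $W=0$, a link $L$ gives a dg module $(M,d)$ over $S[\theta]$ with $d\theta=0$. Its underlying complex is quasi-isomorphic to $\Kh(L)\otimes S$. We extend (K4) by the rule
\begin{equation}\label{eq:grading}
\text{cohomological degree }a\text{ and character }q^j\rho^c\quad\longmapsto\quad\text{bidegree }(a+j,\ j-2c).
\end{equation}
Then $T_i$ has bidegree $(-2i,-2i-4)$, and both $d$ and $\theta$ have bidegree $(1,0)$. Thus $(M,d+\theta)$ is a bigraded complex. We always use bounded representatives of $M$. A quasi-isomorphism between these is also one for $d+\theta$, by filtering by cohomological degree.

\begin{proof}[Proof of Theorem \ref{thm:main}, except for (b)]
By truncating a semifree resolution, we may take $M$ to be a bounded complex of finitely generated free $S$-modules. Choose an equivariant deformation retraction $(p,\iota,h)$ of $(M,d)$ onto $\Kh(L)\otimes S$. The perturbation lemma makes $(M,d+\theta)$ homotopy equivalent to $\Kh(L)\otimes S$ with the differential
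\[
D=\sum_{k\ge1}\pm\,p\,\theta(h\theta)^{k-1}\iota.
\]
The sum is finite because $M$ is bounded. Its $k$th term multiplies characters of the diagonal torus by $\rho^k$. That torus acts trivially on $\Kh(L)$ by Lemma \ref{lem:trivial}, so the matrix entries of $D$ have no constant term. This defines $\cC(L)$. The quadratic part of $D^2=0$ gives $d_id_j+d_jd_i=0$.

The complex $\cC(L)$ is semifree, being filtered by the quantum degree of its generators. Proposition \ref{prop:inv} therefore gives an $S$-linear homotopy equivalence between the complexes of any two diagrams. It is an isomorphism modulo the $T_i$, and hence an isomorphism by the graded Nakayama lemma.

For (a), suppose that a Morse presentation has at most $2i$ strands at every level. By \eqref{eq:W}, the whole construction for this presentation is defined over $\C[T_0,\dots,T_{i-1}]$. Hence $d_i=0$.
\end{proof}

\subsection{Localization}

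A line bundle on $Y_n$, placed on the diagonal, is also a relative kernel. From now on we allow such kernels as extra layers in a link diagram. Cut a diagram at a level with $n$ strands. The two halves give dg modules $\cF$ and $\cF'$ on $U_n\times B$, with $d\theta=-W$ and $d\theta=W$ respectively. Put
\[
\cK=(\cF\otimes^{L}\cF',\ d+\theta).
\]
By the definition of convolution, the complex of the diagram is $R\Gamma(\cK)$. Inserting a line bundle $\cN$ at this level changes it to $R\Gamma(\cK\otimes\cN)$.

The cohomology sheaf $\cH$ of $\cK$ is coherent, and a finite affine cover gives a spectral sequence from $H^*(\cH\otimes\cN)$ to the homology of $R\Gamma(\cK\otimes\cN)$. For equivariant $\cN$ it is bigraded by \eqref{eq:grading}. We write $\cK_T$ for the derived restriction of $\cK$ to a point $T\in B$, and $\cH_T$ for its cohomology sheaf.

\begin{lemma}\label{lem:support}
The sheaf $\cH$ is supported on $\Sigma$, and $\cH_T$ is supported on the fibre $\Sigma_T$.
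\end{lemma}

\begin{proof}
All layers preserve $G$, so $\cF$ is supported on $F_n\times B$. Locally we may represent $\cF$ by a bounded complex of finitely generated free modules with an action of $\theta$. Then $\delta=d+\theta$ is a matrix with $\delta^2=-W$. For a vector field $v$ tangent to $U_n$ we get $v(\delta)\delta+\delta\,v(\delta)=-v(W)$. Thus $v(W)$ acts null-homotopically on $\cK$ and on $\cK_T$. Now apply Lemma \ref{lem:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(a)]
Suppose $E\Lambda\subset\Lambda$. The operator $E$ on $z^{-1}\Lambda/\Lambda$ is traceless. It is nonzero, because $\det E=-T(z)$ is not divisible by $z^2$. So it has at most two invariant lines, and $\Sigma_T$ is finite at every level.

By Lemma \ref{lem:support}, inserting a line bundle then leaves the dimension of the homology unchanged. By (K2), a crossing change amounts to two such insertions and a shift. We may therefore assume that $L$ is an unlink. Its homology lies in homological degree $0$, while every coefficient of $D$ has odd homological degree. Hence $D=0$ and the dimension is $2^\ell$.
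\end{proof}

\begin{example}\label{ex:trefoil}
The positive trefoil has generators $a,b,c,f$ in bidegrees $(0,1)$, $(0,3)$, $(2,5)$, $(3,9)$. Theorem \ref{thm:growth}(a) for $T=1$ and $T=z$, together with the gradings, forces $Dc=T_0f$ and $Db=T_1f$ after rescaling. In particular $d_0\neq0$.
\end{example}

\subsection{Full twists as line bundles}

Let $X^0\subset Y_n$ be the divisor $\Lambda_1=\Lambda_0+\C z^{-1}e_1$. It misses $\Sigma$, because $Ee_1=e_2$. Put
\[
\cM_i=\cO(X^0+X^1+\dots+X^{i-1}),\qquad \cM=\cM_1\otimes\dots\otimes\cM_m.
\]
By (K1), $\cM_i\cong\cE_i^\vee$ and $\cM\cong\det(\Lambda_m/\Lambda_0)^\vee$ up to characters of $\TT$.

\begin{proposition}\label{prop:twist}
Let $L_k$ be obtained from a link diagram by inserting $k\in\mathbb Z$ negative full twists on the $m$ leftmost strands at some level. Up to a grading shift,
\[
\cC(L_k)\simeq R\Gamma(\cK\otimes\cM^k).
\]
If the $m$ strands are coherently oriented, the right-hand side is $\cC(L_k)$ with its quantum degree raised by $km(m-1)$.
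\end{proposition}

\begin{proof}
By (K1) we have $\cM_{i+1}\boxtimes\cM_i^{-1}\cong(\cE_{i+1}^\vee\boxtimes\cE_i)\{2\}$. So (K2) reads $\cS_i^{-1}\cong\cM_i^{-1}*\cS_i*\cM_{i+1}$. This holds for relative kernels too, since both sides are sheaves. Hence $\cM_{i+1}\cong\cS_i^{-1}*\cM_i*\cS_i^{-1}$, and by induction
\[
\cM_i\cong\cS_{i-1}^{-1}*\dots*\cS_1^{-1}*\cM_1*\cS_1^{-1}*\dots*\cS_{i-1}^{-1}.
\]
A layer $\cM_1^{\pm1}$ can be deleted from any diagram. Indeed, the section $\cO\to\cO(X^0)$ is invertible near $\Sigma$, so by Lemma \ref{lem:support} it becomes a quasi-isomorphism after tensoring with the complex $\cK$ of that level. Inserting $\cM_i$ is therefore the same as inserting the negative Jucys--Murphy braid on $i$ strands. The product of these braids for $i\le m$ is the negative full twist. The shift is read off from (K2) and \eqref{eq:grading}.
\end{proof}

\section{Torus braids with any number of strands}\label{sec:torus}

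After an isotopy, every twist family has the form of Proposition \ref{prop:twist}. We keep its notation and put $r=\lfloor m/2\rfloor$.

\subsection{Upper bounds}

Let $\Xi_T$ be the projective variety of $E$-stable modules $\Lambda\supset\Lambda_0$ with $\dim\Lambda/\Lambda_0=m$. The map $\Lambda_\bullet\mapsto\Lambda_m$ sends $\Sigma_T$ to $\Xi_T$, and $\cM$ is the pullback of the Pl\"ucker bundle.

Given $\Lambda\in\Xi_T$, let $b$ be maximal with $z^{-b}\Lambda_0\subset\Lambda$, and put $c=m-2b$. Then $z^b\Lambda=\Lambda_0+\C[z]z^{-c}v$ for some $v\in\Lambda_0\setminus z\Lambda_0$. If $c>0$, then $v$ is an eigenvector of $E$ modulo $z$, so we can normalize $v=e_2+u(z)e_1$ with $u$ unique modulo $z^c$. We have
\begin{equation}\label{eq:eigen}
E(e_2+ue_1)=u\cdot(e_2+ue_1)+(T-u^2)e_1.
\end{equation}
Hence $\Xi_T$ is the union of the strata
\[
\Xi_T^b\cong\{u\in\C[z]/(z^{m-2b})\mid u^2=T\},\qquad0\le b\le r.
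\]

\begin{proof}[Proof of Theorem \ref{thm:growth}(b)]
Fix $u\in\Xi_T^b$. Any other point $u'$ satisfies $(u-u')(u+u')\equiv0\bmod z^c$. One factor has order at least $c/2$, so $\dim\Xi_T^b\le c/2$. If $c>N$, then $u$ has order $N/2$. One factor then has order at most $N/2$ and the other has order at least $c-N/2$, so $\dim\Xi_T^b\le N/2$. In all cases
\[
\dim\Xi_T\le\lfloor\min(m,N)/2\rfloor.
\]
The higher direct images of $\cH_T$ under $\Lambda_\bullet\mapsto\Lambda_m$ are coherent sheaves supported on $\Xi_T$. The cohomology of their twists by the $k$th power of a line bundle has dimension $O(|k|^{\dim\Xi_T})$ \cite[Example 1.2.33]{Laz04}. Proposition \ref{prop:twist} and the Leray spectral sequence give the claim.
\end{proof}

\subsection{Recursions}

For $0\le b\le r$, let $\alpha_b$ be the Pl\"ucker coordinate of $\Lambda_m/\Lambda_0$ indexed by the vectors
\[
z^{-1}e_1,\dots,z^{-b}e_1,\qquad z^{-1}e_2,\dots,z^{-(m-b)}e_2.
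\]
It is a section of $\cM$, and it does not vanish on $\Xi^b_T$.

The set $\Omega=\{\alpha_0\ne0\}\subset Y_n$ is the complement of $X^0\cup\dots\cup X^{m-1}$. It is an iterated $\mathbb P^1$-bundle over $\mathbb A^m$, so its units are constant. Thus $\alpha_0$ is a multiple of the canonical section of $\cM$ and has trivial character. Comparing the two lists of vectors shows that $\alpha_b$ has character $q^{-2b(m-b)}\rho^b$. Its bidegree is therefore
\begin{equation}\label{eq:alpha}
\deg\alpha_b=\big(-2b(m-b),\,-2b(m-b+1)\big)=v_0-v_b.
\end{equation}

Let $H_k$ be the homology of $R\Gamma(\cK_0\otimes\cM^k)$, where $\cK_0$ is the restriction to $T=0$. It is a shift of $\Kh(L_k)$.

\begin{proposition}\label{prop:fg}
The sum $H=\bigoplus_{k\ge0}H_k$ is a finitely generated module over the polynomial ring $A=\C[\alpha_0,\dots,\alpha_r]$. In each fixed bidegree, $\alpha_0\colon H_k\to H_{k+1}$ is an isomorphism for large $k$. This stabilization also holds if only some, or none, of the $T_i$ are set to zero.
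\end{proposition}

\begin{proof}
The support of $\cH_0$ is projective, and the $\alpha_b$ have no common zero on it. They define a morphism from it to $\mathbb P^r$ under which $\cO(1)$ pulls back to $\cM$. By the Leray spectral sequence and Serre's theorems, $\bigoplus_{k\ge0}H^*(\cH_0\otimes\cM^k)$ is finitely generated over $A$. The spectral sequence converging to $H$ is $A$-linear, so $H$ is finitely generated too.

The kernel and cokernel of $\alpha_0$ on $H$ are finitely generated over $\C[\alpha_1,\dots,\alpha_r]$. By \eqref{eq:alpha}, their $k$th parts lie in homological degrees at most $C-k$ for a constant $C$. After Gaussian elimination, the cone of $\alpha_0\colon\cC(L_k)\to\cC(L_{k+1})$ is thus a free $S$-module generated in such degrees. Since $S$ lies in nonpositive homological degrees, this cone and its quotients vanish in a fixed bidegree for large $k$.
\end{proof}

\subsection{The stable limit and the GOR-conjecture}

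Now let $\gamma$ be any braid on $m\ge2$ strands, and let $L_k$ be the closure of $\gamma$ times $k$ negative full twists. Present the closure of $\gamma$ as $m$ nested cups, then $\gamma$ on the $m$ leftmost strands, then $m$ nested caps. Cut it just above the cups. We postpone the proof of the next statement to Section \ref{sec:local}.

\begin{proposition}\label{prop:local}
Up to a grading shift, the colimit of the complexes $R\Gamma(\cK\otimes\cM^k)$ along $\alpha_0$ is the Koszul complex of
\[
T_0-s_0,\ \dots,\ T_{m-1}-s_{m-1}\qquad\text{over }S[x_0,\dots,x_{m-1}],
\]
compatibly with specialization of the $T_i$. The variable $x_i$ has bidegree $(-2i,-2i-2)$, and $\alpha_b/\alpha_0$ acts by a homogeneous polynomial of degree $b$ in the $x_i$. The shift depends on $\gamma$ only through a quantum shift by its writhe.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Apply Propositions \ref{prop:twist}, \ref{prop:fg} and \ref{prop:local} to the braids $\gamma=(\sigma_1\cdots\sigma_{m-1})^{-c}$ with $0\le c<m$. The sequence $T_k-s_k$ is regular, and the quotient by it is the stated ring. Setting all $T_i=0$ gives the Koszul complex of the $s_k$.
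\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Example \ref{ex:trefoil} covers $d_0$. Let $m\ge2$, and set all variables except $t=T_{m-1}$ to zero. The stable homology then has the $\C[t]$-module $\C[x_0,\dots,x_{m-1}]/(s_0,\dots,s_{m-2})$ as a direct summand, with $t$ acting as $s_{m-1}$. The element $x_0$ is not divisible by $t$, since the $s_k$ are quadratic.

Put $x(z)=\sum x_iz^i$. The coefficient of $z^{m-2}$ in the identity $x\cdot(x^2)'=2x'\cdot x^2$ shows that
\[
(m-1)x_0s_{m-1}\in(s_0,\dots,s_{m-2}).
\]
So $tx_0=0$. By Proposition \ref{prop:fg}, the homology of $\cC(T(m,-n))\otimes_S\C[t]$ has a summand $\C[t]/(t)$ for large $n$. This graded complex is a direct sum of single free generators and two-term complexes with differential $t^a$, $a\ge1$. Hence $a=1$ occurs, and $d_{m-1}\ne0$.
\end{proof}

\subsection{Asymptotics of the Betti numbers}

The quadrics $s_k$ are the coefficients of $x(z)^2$ modulo $z^m$. Their zero set is the $r$-dimensional linear space $V=\{x_0=\dots=x_{m-r-1}=0\}$.

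\begin{lemma}\label{lem:length}
At the generic point of $V$, the Koszul homology of $s_0,\dots,s_{m-1}$ has total length $c_m$. Half of it lies in even degrees and half in odd degrees.
\end{lemma}

\begin{proof}
Put $h=m-r$. Consider the product $x(z)=p(z)w(z)$, where $p$ is monic of degree $h$ and $\deg w<r$. The map $(p,w)\mapsto x$ is \'etale where $p$ and $w$ are coprime. It therefore gives coordinates near a general point of $V$, where $p=z^h$ and $w(0)\ne0$. In these coordinates the ideal $I=(s_0,\dots,s_{m-1})$ is defined by $p^2\equiv0\bmod z^m$.

Write $P(y)=y^hp(1/y)=1+p_1y+\dots+p_hy^h$. If $m=2r$, the condition is $P^2=1$, which is equivalent to $P=1$. The quotient by $I$ has length $1$. If $m=2r+1$, the condition is $P^2=1+2p_1y$, which is equivalent to the identity of power series
\[
P=\sum_{i\ge0}\binom{1/2}{i}(2p_1y)^i.
\]
This determines $p_2,\dots,p_{r+1}$ and imposes $p_1^{r+2}=0$. The quotient has length $r+2$.

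In both cases $I$ is locally a complete intersection of codimension $h$. An invertible change of its $m$ generators makes $h$ of them a regular sequence and the other $r$ zero. So the Koszul homology is the quotient by $I$ tensored with an exterior algebra on $r\ge1$ generators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
We first compute the rank of $H$ over $A$. It equals the rank of $\operatorname{colim}_kH_k$ over $A_0=\C[\alpha_1/\alpha_0,\dots,\alpha_r/\alpha_0]$. By Proposition \ref{prop:local} this colimit is the Koszul homology of the $s_k$, and by Proposition \ref{prop:fg} it is finite over $A_0$. Hence $\C[V]$, a quotient of its part in Koszul degree zero, is finite over $A_0$ too.

The $\alpha_b/\alpha_0$ thus form a homogeneous system of parameters in $\C[V]$, of degrees $1,\dots,r$. So $\C[V]$ has rank $r!$ over $A_0$. By Lemma \ref{lem:length}, the rank of $H$ is $r!\,c_m$.

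Choose a free submodule of $H$ of this rank with a homogeneous basis. The quotient is a finitely generated torsion module, so its $k$th part has dimension $O(k^{r-1})$. Therefore
\[
\dim H_k=r!\,c_m\binom{k+r}{r}+O(k^{r-1})=c_mk^r+O(k^{r-1}).
\]
Up to the same error and bounded shifts, the bidegrees in $H_k$ are those of the monomials $\alpha_0^{k_0}\cdots\alpha_r^{k_r}$ with $\sum k_b=k$, each counted $r!\,c_m$ times. By \eqref{eq:alpha} and Proposition \ref{prop:twist}, such a monomial contributes to $\Kh(L_k)$ in bidegree $-\sum k_bv_b+O(1)$. The points $(k_0,\dots,k_r)/k$ equidistribute in the simplex.

Finally, take $\gamma=(\sigma_1\cdots\sigma_{m-1})^{-c}$ and $n=km+c$, and pass to mirror images, which negates all bidegrees.
\end{proof}

\begin{corollary}\label{cor:bulk}
Let $m=4$ or $m=5$. There is a constant $C$ with the following property. Suppose that $(i,j)$ lies in the triangle with vertices $\frac nmv_0,\frac nmv_1,\frac nmv_2$, at distance at least $C$ from its boundary, and that $j\equiv\gcd(m,n)\bmod2$. Then $\dim\Kh^{i,j}(T(m,n))$ is $2$ for $m=4$ and $8$ for $m=5$.
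\end{corollary}

\begin{proof}
Grade $H$ by $k$ and by bidegree. The degrees of $\alpha_0,\alpha_1,\alpha_2$ are linearly independent. By finite generation, $H\to H[(\alpha_0\alpha_1\alpha_2)^{-1}]$ is an isomorphism in all degrees deep enough inside the cone they span.

On $V$, the characters force $\alpha_1/\alpha_0$ and $\alpha_2/\alpha_0$ to be nonzero multiples of $x_{m-1}$ and $x_{m-2}^2$. So each $k$th part of the localization is filtered by $c_m$ shifted copies of $\C[x_{m-2}^{\pm1},x_{m-1}^{\pm1}]$. This ring is one-dimensional in every bidegree in $(2\mathbb Z)^2$. By Lemma \ref{lem:length}, half of the copies lie in each homological parity. All quantum degrees have the parity of the number of components. Hence the dimension is $c_m/2$.
\end{proof}

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}

Cohomology commutes with filtered colimits, so the colimit is the derived global sections of $\cK$ over $(\Omega\cap U_{2m})\times B$.

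\textbf{Step 1: removing the braid.} The set $\Omega$ is defined by a condition on $\Lambda_m$, so the correspondences $Z^i$ with $i<m$ preserve it. It also misses $X^i$, so over $\Omega$ the variety $Z^i$ is the diagonal. By (K1) and (K2), both $\cS_i$ and $\cS_i^{-1}$ restrict to the identity kernel there. Each crossing of $\gamma$ therefore only shifts the quantum degree by its sign, and we may assume that $\gamma$ is trivial.

By (K1), $\cF$ and $\cF'$ are then shifted line bundles, with $\theta=0$, on $R\times B$, where
\[
R=\{\Lambda_{m+j}=z^{-j}\Lambda_{m-j}\text{ for }1\le j\le m\}\subset F_{2m}.
\]
The set $R^\circ=R\cap\Omega$ is an affine space with coordinates $x_0,\dots,x_{m-1}$. Explicitly, for $i\le m$,
\[
\Lambda_i=g\cdot\big(\C[z]e_1\oplus\C[z]z^{-i}e_2\big),\qquad g=\begin{pmatrix}1&x(z)\\0&1\end{pmatrix}.
\]
The coordinate $x_i$ has character $q^{-2i}\rho$, and hence bidegree $(-2i,-2i-2)$. The function $\alpha_b/\alpha_0$ has weight $\rho^b$ under the diagonal torus, so it is homogeneous of degree $b$. Equivariant line bundles on $R^\circ$ are trivial up to a character.

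\textbf{Step 2: the normal derivatives of $W$.} For $1\le i\le m$ put
\[
\xi_i=g\begin{pmatrix}0&0\\z^{-i}&0\end{pmatrix}g^{-1}.
\]
This matrix preserves $\Lambda_i$ but not $\Lambda_{i-1}$. On $R^\circ$ it therefore preserves $\Lambda_{2m-i}$ but not $\Lambda_{2m-i+1}$. Let $w_i$ be the vector field along $R^\circ$ that applies $1+\varepsilon\xi_i$ to all $\Lambda_j$ with $j\ge2m-i$. The first module that it moves is $\Lambda_{2m-i+1}$. Since $R$ is a section of $Y_{2m}\to Y_m$, the $w_i$ form a basis of the normal bundle of $R^\circ$ consisting of $\TT$-eigenvectors.

By \eqref{eq:eigen}, the upper right entry of $g^{-1}Eg$ is $T(z)-x(z)^2$. Lemma \ref{lem:crit} gives
\begin{equation}\label{eq:normal}
dW(w_i)=\Res\,z^{-i}\big(T(z)-x(z)^2\big)=T_{i-1}-s_{i-1}.
\end{equation}

\textbf{Step 3: a free model.} By Sumihiro's theorem \cite{Sum74}, every $\TT$-stable open neighbourhood of the origin of $R^\circ$ in $\Omega\cap U_{2m}$ contains a $\TT$-stable affine one. Each of them contains all of $R^\circ$, since $\TT$ contracts $R^\circ$ to the origin.

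On such an affine set $U'$, choose eigenfunctions $y_1,\dots,y_m$ that vanish on $R^\circ$ and satisfy $dy_i(w_j)=\delta_{ij}$. After shrinking $U'$, they form a regular sequence generating the ideal of $R^\circ$. The function $W$ vanishes on $R\times B$, so $W=\sum f_iy_i$ for eigenfunctions $f_i$ on $U'\times B$. By \eqref{eq:normal}, $f_i$ restricts to $T_{i-1}-s_{i-1}$ on $R^\circ\times B$.

Let $\cO[\eta_1,\dots,\eta_m]$ be the Koszul complex with $d\eta_i=y_i$, and let $\theta$ act as multiplication by $-\sum f_i\eta_i$. Then $\theta^2=0$ and $[d,\theta]=-W$. The augmentation to $\cO_{R^\circ\times B}$ is a $\theta$-linear quasi-isomorphism. Up to a shift, this is therefore a free model of $\cF$ on $U'\times B$.

Tensoring with $\cF'$ sets the $y_i$ to zero. It kills $d$ and leaves the complex
\[
\Big(S[x_0,\dots,x_{m-1}][\eta_1,\dots,\eta_m],\ \ -\sum_{i=1}^m(T_{i-1}-s_{i-1})\,\eta_i\Big).
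\]
Over $\Omega$ the complex $\cK$ is supported on $R^\circ\times B$, which lies in the affine open set $U'\times B$. So the displayed complex computes its derived global sections. It is the required Koszul complex up to a shift. It is free over $S$, so the identification is compatible with specializing the $T_i$. \qed

\end{document}
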